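\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
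\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Selmer groups of abelian surfaces and Bessel periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a modular abelian surface with small endomorphism ring over a totally real field $F$, and let $\chi$ be a ring class character of a CM extension $K/F$. Under a condition on local root numbers, we prove that the $\chi$-part of the Mordell--Weil group of $A$ is finite when $L(A/K,\chi,1)\neq0$, as the Birch and Swinnerton-Dyer conjecture predicts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic expectation in arithmetic is that a non-zero central $L$-value forces the corresponding Selmer group to be finite. This paper proves it for modular abelian surfaces over totally real fields, twisted by ring class characters of a CM extension.

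We first fix the setting. Let $F$ be a totally real field, $K/F$ a totally imaginary quadratic extension, and $A/F$ an abelian surface. Let $\chi$ be a ring class character of $K$, that is, a finite order Hecke character trivial on $\bA_F^\times$, and let $K_\chi$ be the field that it cuts out. We assume the following.
\begin{itemize}
\item[(a)] $\End(A_K)=\bZ$, and $\End(A_{\overline\bQ})\otimes\bR$ is $\bR$ or $\bR\times\bR$.
\item[(b)] $A$ is modular: its local parameters are those of a cuspidal automorphic representation of $\GL_4(\bA_F)$ of symplectic type.
\item[(c)] The local root number $w(A/K_v,\chi)$ is $+1$ at each finite place $v$ of $F$ that does not split in $K$.
\end{itemize}
Condition (a) holds whenever $\End(A_{\overline\bQ})=\bZ$. Condition (c) holds whenever the primes of bad reduction split in $K$. Boxer, Calegari, Gee and Pilloni proved (b) potentially in \cite{BCGP1}, and for a positive proportion of abelian surfaces over $\bQ$ in \cite{BCGP2}. The Birch and Swinnerton-Dyer conjecture contains the following statement.

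\begin{conjecture}\label{conj}
If $L(A/K,\chi,1)\ne0$, then $(A(K_\chi)\otimes\bC)^\chi=0$.
\end{conjecture}

The analogue for abelian varieties of $\GL_2$-type is due to Bertolini--Darmon, Longo and Nekov\'a\v r; see \cite{BD,Ne2}. For four-dimensional symplectic Galois representations of regular weight there are results of Loeffler--Zerbes \cite{LZ} and Sweeting \cite{Sw2}. An abelian surface has irregular weight. For $F=\bQ$, Loeffler and Zerbes \cite{LZ} deduce the finiteness of $A(\bQ)$ from $L(A,1)\ne0$ under an unproved hypothesis on the eigenvariety at the point given by $A$. Their Euler system is built from Siegel units, so it is available only over $\bQ$. We prove Conjecture \ref{conj} over every totally real field, with no hypothesis on eigenvarieties.

\begin{theorem}[Theorem \ref{thm:final}]\label{thm:main}
Assume {\rm(a)}, {\rm(b)}, {\rm(c)} and $L(A/K,\chi,1)\neq0$. Then
\[
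H^1_f(K,V_p(A)\otimes\chi)=0
\]
for a set of primes $p$ of positive density. In particular, Conjecture \ref{conj} holds, and for these $p$ the $\chi$-part of the $p$-primary Tate--Shafarevich group of $A/K_\chi$ is finite.
\end{theorem}

For $\chi=1$, the theorem says that $L(A/K,1)\ne0$ implies the finiteness of $A(K)$. It also applies to elliptic curves over fields that are neither totally real nor CM.

\begin{corollary}
Let $L\ne K$ be a quadratic extension of $F$ of any signature. Let $E/L$ be a modular elliptic curve without complex multiplication, not geometrically isogenous to its conjugate over $F$. Suppose that every prime of $F$ that ramifies in $L$ or lies below a bad prime of $E$ splits in $K$. If $L(E/LK,1)\neq0$, then $E(LK)$ is finite.
\end{corollary}

\begin{proof}
The Weil restriction of $E$ to $F$ satisfies (a) and (c). It satisfies (b) by automorphic induction.
\end{proof}

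\begin{remark}
We do not prove that $L(A/F,1)\ne0$ alone implies the finiteness of $A(F)$. For that one also needs a suitable quadratic twist with non-zero central value. Like \cite{BCGP1,BCGP2,LZ}, we use the endoscopic classification \cite{GT,Mok}, and we inherit its dependence on the twisted weighted fundamental lemma.
\end{remark}

Our starting point is the work of Kurihara \cite{Ku} and Sakamoto \cite{Sa}. There the Selmer group of an elliptic curve is controlled by an Euler system of rank $0$, namely the Mazur--Tate elements of varying tame conductor. In \cite{Sa} the link with Galois cohomology comes from Kato's Euler system. For $A$ we have neither modular symbols nor Kato's classes. We replace the former by Bessel periods, which are finite sums of Fourier coefficients of Hilbert--Siegel modular forms, and the latter by Eisenstein congruences.

In \S\ref{sec:sel} we attach to a set $Q$ of auxiliary primes the determinant $D_Q$ of a Selmer complex. In \S\ref{sec:eis} we show, in regular weight, that $D_Q$ divides the corresponding $L$-function $\theta_Q$. Ribet's method on $\U(3,3)$ says roughly that zeros of $\theta_Q$ are zeros of $D_Q$, which is the opposite direction. The main point is that this can be reversed: after enlarging $Q$, vanishing Euler factors force a zero of $\theta_Q$ on every branch of $D_Q$. In \S\ref{sec:main} we pass to weight two in a Hida family. The tame variables make the divisor of $D_Q$ flat over the Hecke algebra, and this is why its singularities do not matter.

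Several ideas are borrowed. Cohomology classes were constructed from vanishing Euler factors by Kurihara \cite{Ku}, and from congruences by Urban \cite{Ur}. Our use of Klingen Eisenstein series follows Skinner--Urban \cite{SU} and Wan \cite{Wan}. Ultraproducts of primes are used as in \cite{Sw1}. Passing to irregular weight through a family is the strategy of \cite{BDR,LZ}, and Bessel periods were $p$-adically interpolated in \cite{HY}.

\section{Selmer complexes and auxiliary primes}\label{sec:sel}

We write $c$ for a complex conjugation, $g^c=cgc^{-1}$, and $\bar\fq$ for the conjugate of a prime $\fq$ of $K$. Frobenius elements are arithmetic, and the cyclotomic character $\ep$ has Hodge--Tate weight $1$. We identify $\bC$ with $\overline\bQ_p$.

\subsection{The prime $p$}

Let $\beta\in\mathrm{Sym}_2(F)$ be a matrix of the norm form of $K/F$. Let $S_0$ be a finite set of primes of $F$, containing those above $2$ and those ramified over $\bQ$, outside which $A$, $K$ and $\chi$ are unramified and $\beta$ is unimodular.

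\begin{lemma}\label{lem:p}
A set of primes $p>7$ of positive density has the following properties.
\begin{itemize}
\item[(1)] $p$ is prime to $S_0$, to $h_K$ and to the degree of a polarization. It splits completely in $K_\chi$ and $\bQ(\chi)$, and $A(K_{\chi,w})[p]=0$ for all $w$ above $S_0$.
\item[(2)] $A[p]$ is absolutely irreducible over $K$, and the image of $G_K$ on $T_p(A)$ contains $\mathrm{Sp}_4(\bZ_p)$ or $\mathrm{SL}_2(\bZ_p)^2$.
\item[(3)] $A$ is ordinary at each $v\mid p$, and its unit roots $\alpha_v,\alpha'_v$ are such that $1,\alpha_v,\alpha_v'$ are distinct modulo $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider large primes that split completely in a sufficiently large number field. Then (1) is clear, and (2) follows from theorems of Faltings, Serre and Ribet (see \cite[\S9.2]{BCGP1}). Let $X^4-t_1X^3+t_2X^2-pt_1X+p^2$ be the Frobenius polynomial at $v$. If (3) fails, one of $t_2$, $t_1^2-4t_2$, $1-t_1+t_2$ equals $np$ with $|n|$ absolutely bounded. Each such equation defines a hypersurface in the connected monodromy group, which is $\mathrm{GSp}_4$ or $\GL_2\times_{\det}\GL_2$. So it holds for a set of primes of density zero.
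\end{proof}

Fix a large such $p$, and let $S$ consist of $S_0$ and the places above $p\infty$. The two groups in (2) are perfect, so they remain in the image after any solvable extension of $K$. Both contain $-1$, and both contain an element whose coinvariants on $A[p]$ have dimension one.

\subsection{Selmer complexes}

Let $R$ be a complete noetherian local $\bZ_p$-algebra with finite residue field. Let $T$ be a deformation of $A[p]\otimes\chi$ to $R$, as a representation of $G_K$ unramified outside $S$. We suppose given, for each $\fp\mid p$, a $G_{K_\fp}$-stable direct summand $T_\fp^+$ lifting the connected part of $A[p]$.

Put $K_m=K(\mu_{p^m},(\cO_{K,S}^\times)^{1/p^m})$ and $K_\infty=\bigcup K_m$. A prime $\fq\notin S$ of $K$ is \emph{admissible} if it has degree one and splits completely in $K_1$. Let $m$ be maximal such that $\fq$ splits completely in $K_m$. As $p\nmid h_K$, class field theory gives a surjection
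\[
\lambda_\fq\colon G_K\longrightarrow\Delta_\fq:=\bZ/p^m
\]
that is totally ramified at $\fq$, unramified elsewhere, and trivial on the decomposition groups at $S$. We take $\lambda_{\bar\fq}(g)=\lambda_\fq(g^c)$. For a finite set $Q$ of admissible primes, put $\Delta_Q=\prod\Delta_\fq$, and let $\Psi_Q\colon G_K\to\bZ_p[\Delta_Q]^\times$ be the tautological character.

Let $C_Q$ be the Selmer complex \cite{Ne1} of $T\otimes\Psi_Q$, with local condition $T_\fp^+$ at $\fp\mid p$ and no condition at $S_0\cup Q$. The local cohomology at $S_0$ vanishes by Lemma \ref{lem:p}(1). Since $A[p]$ is irreducible and the Euler characteristic is zero, $C_Q$ is represented by a square matrix over $R[\Delta_Q]$ in degrees $1$ and $2$. Its size is bounded in terms of $\#Q$. Let $D_Q$ be its determinant, which is defined up to a unit. Comparing local conditions at $\fq\notin Q$ gives
\begin{equation}\label{eq:norm}
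D_{Q\cup\{\fq\}}\longmapsto P_\fq D_Q\quad\text{in }R[\Delta_Q],\qquad P_\fq:=\det(1-N\fq^{-1}\Fr_\fq\mid T\otimes\Psi_Q).
\end{equation}

We also fix distinct, pairwise non-conjugate admissible primes $\fr_1,\fr_2,\dots$ and surjections $\nu_m\colon G_K\to\Delta_{\fr_m}\to\bZ/p^m$. We require that $\Fr_{\fr_m}$ act as $-1$ on $A[p]\otimes\chi$, and that the decomposition group of any given prime be killed by $\nu_m$ for $m$ large. The last condition asks that $\fr_m$ split in a larger Kummer extension. So the Chebotarev density theorem provides such primes.

\subsection{Passage to the limit}

Fix a non-principal ultrafilter on the positive integers. An \emph{auxiliary prime} is a sequence $\fq=(\fq_n)$ of admissible primes such that $\#\Delta_{\fq_n}\to\infty$ along the ultrafilter. Let $Q$ be a finite set of auxiliary primes, distinct at each index. The rings $R[\Delta_{Q_n}]$ are quotients of
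\[
R[[x]]:=R[[x_\fq:\fq\in Q]],
\]
with $1+x_\fq$ mapping to the generator of $\Delta_{\fq_n}$. By compactness, every sequence of elements of these rings has a limit in $R[[x]]$. Thus $C_Q$ and $D_Q$ are defined over $R[[x]]$, and \eqref{eq:norm} holds with $N\fq=1$. Exact triangles and duality pass to the limit, as one checks over each finite quotient of $R[[x]]$. If the coefficients involve the maximal unramified extension $\bZ_p^\nr$, the limit has coefficients in the complete unramified discrete valuation ring
\[
\cW:=\varprojlim_m\,(\text{ultrapower of }\bZ_p^\nr/p^m).
\]

Let $\cG$ be the ultrapower of $G_K$. Galois representations extend to $\cG$, and an auxiliary prime gives a homomorphism $\lambda_\fq\colon\cG\to\bZ_p$ and a Frobenius element $g_\fq\in\cG$. We use two facts repeatedly.
\begin{itemize}
\item Let $g\in\cG$ act trivially on $K_\infty$, and take countably many homomorphisms or cocycles on $\cG$ obtained as limits. Then there is a new auxiliary prime $\fq$ such that they have the same values at $g_\fq$ as at $g$. This is the Chebotarev density theorem at each index.
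\item Multiplying $g$ by inertia elements, we can prescribe $\lambda_\fq(g)$ for $\fq\in Q$, and also $\nu_m(g)$ and $\nu_m(g^c)$. This does not change the action of $g$ on anything unramified at the primes concerned.
\end{itemize}

Now let $R$ be $\bF_p$ or the ring of integers $\cO$ of a $p$-adic field. A \emph{point} $z$ is the closed point of $R[[x]]$ in the first case, and a closed point of $R[[x]][1/p]$ in the second. Let $V_z$ be the fibre of $T\otimes\Psi_Q$ at $z$, an absolutely irreducible representation of $\cG$.

We call $z$ \emph{good} if $x_\fq(z)\ne0$ or $P_\fq(z)\neq0$ for every $\fq\in Q$. This means that the local cohomology at $Q$ vanishes. For good $z$, let $\Sel_z$ be the $H^1$ of the fibre of $C_Q$, and let $\Sel_z^*$ be the dual of its $H^2$. They have the same dimension $r(z)$. By Lemma \ref{lem:p}(3) and duality, they are spaces of classes of bounded cocycles on $\cG$, with values in $V_z$ and $V_z^*(1)$ respectively.

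We say that new auxiliary primes $\fl_1,\dots,\fl_k$ are \emph{independent at $z$} if each $V_z/(g_{\fl_i}-1)V_z$ is a line, and both maps
\[
\Sel_z\to\bigoplus_iV_z/(g_{\fl_i}-1)V_z,\qquad \Sel^*_z\to\bigoplus_iV^*_z(1)/(g_{\fl_i}-1)V^*_z(1)
\]
given by evaluation at the $g_{\fl_i}$ are surjective.

\begin{lemma}\label{lem:cheb}
Let $z$ be good. Let $\cN\subset\cG$ be the common kernel of $V_z$, of the action on $K_\infty K_\chi$, of countably many characters obtained as limits and, if $R=\cO$, of a semisimple $p$-adic representation $W$ of $G_K$. Then restriction to $\cN$ is injective on $\Sel_z$ and $\Sel_z^*$.

If $g$ fixes $K_\infty$ and $V_z/(g-1)V_z$ is a line, there are $r(z)$ auxiliary primes, independent at $z$, with Frobenius elements in $g\cN$.
\end{lemma}

\begin{proof}
Let $H$ be the closed second derived subgroup of the profinite group $\cG/\cN$. It acts faithfully on $V_z\oplus W$, and it has no invariants on $V_z$ or $V_z^*(1)$ by Lemma \ref{lem:p}(2). If $R=\bF_p$, then $-1$ is central in $H$. If $R=\cO$, then $H$ is a compact $p$-adic Lie group with semisimple Lie algebra, and bounded cocycles on it are continuous. In both cases our cocycles on $H$ are coboundaries. Inflation and restriction give the first claim.

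The values on $\cN$ of a non-zero class $s$ therefore span the whole representation. So the $h\in\cN$ for which $s(gh)$ vanishes in the coinvariants of $g$ lie in one coset of a subgroup of index at least $p$. Two such cosets do not cover $\cN$. Hence one prime detects any given pair of non-zero classes in $\Sel_z$ and $\Sel_z^*$. We apply this $r(z)$ times, to classes not detected so far.
\end{proof}

The next lemma plays the role of the comparison between Kurihara numbers and transverse Selmer groups in \cite[\S4.2]{Sa}.

\begin{lemma}\label{lem:first}
Let $z$ be good and let $\fl_1,\dots,\fl_k$ be independent at $z$. Let $Q'$ be obtained from $Q$ by adding these primes, and possibly further primes $\fq$ with $P_\fq(z)\ne0$. Regard $z$ as a point at which the new variables vanish. Then, in the completed local ring at $z$, the complex $C_{Q'}$ is represented by a matrix of size $r(z)$ vanishing at $z$, whose $i$-th row has linear part $x_{\fl_i}e_i$ for $i\le k$. Here $e_i$ is the $i$-th unit vector.

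In particular, if $k=r(z)$, the leading form of $D_{Q'}$ at $z$ is a non-zero constant times $x_{\fl_1}\cdots x_{\fl_k}$.
\end{lemma}

\begin{proof}
By global duality and the surjectivity for $\Sel_z^*$, relaxing the conditions at the $\fl_i$ does not enlarge $\Sel_z$. So a minimal matrix has size $r(z)$. Its linear part is the obstruction to lifting a class $s\in\Sel_z$ to first order.

In the limit, the local cohomology at $\fl=\fl_i$ is computed by the Koszul complex of $g_\fl-1$ and $\sigma-1$, where the inertia generator $\sigma$ acts by $1+x_\fl$. A $1$-cochain $s$ has coboundary $(\sigma-1)s(g_\fl)-(g_\fl-1)s(\sigma)$. Our class is unramified at $\fl$. So its obstruction maps to $x_\fl\,s(g_\fl)$ in the local $H^2$, which is $V_z/(g_\fl-1)V_z$. These $k$ functionals of $s$ are linearly independent, and suitable bases give the claim.
\end{proof}

\subsection{The anticyclotomic locus}

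Suppose that $Q=\bar Q$. The \emph{anticyclotomic locus} is defined by the equations $(1+x_\fq)(1+x_{\bar\fq})=1$. We write $R[[x]]^-$ for its ring of functions.

\begin{proposition}\label{prop:Q}
Let $T=T_p(A)\otimes\chi$. There is a set $Q=\bar Q$ of auxiliary primes such that:
\begin{itemize}
\item[(1)] $\nu_m(g_\fq)=1$ in $\bZ/p^m$, $\chi(g_\fq)=1$ and $\det(1-g_\fq\mid T)\neq0$, for all $m$ and $\fq\in Q$;
\item[(2)] $D_Q\not\equiv0\pmod p$;
\item[(3)] the matrix of $C_Q$ has corank at most one over the fraction field of $\bZ_p[[x]]^-$.
\end{itemize}
\end{proposition}

\begin{proof}
We impose the conditions on $\nu_m$ and $\chi$ throughout, by including these characters, their conjugates and the $\lambda_\fq$ in the definition of $\cN$. Start with a pair $\fq_0,\bar\fq_0$ whose Frobenius acts as $-1$ on $T$. Every later prime $\fl$ will have $\lambda_{\fq_0}(g_\fl)=1$, and all other earlier coordinates zero. Then $P_\fl$ and $P_{\bar\fl}$ are non-zero modulo $p$. So (2), once achieved, persists by \eqref{eq:norm}.

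Apply Lemma \ref{lem:cheb} over $\bF_p$, with $g$ having one-dimensional coinvariants on $A[p]$. Lemma \ref{lem:first} gives (2), and we then add the conjugate primes. The Frobenius elements here may still be changed by a subgroup of finite index in $\cN$. Its image on $T_p(A)$ contains an open subgroup of the group in Lemma \ref{lem:p}(2), so we can arrange (1).

Suppose that the generic corank $r$ in (3) is at least $2$. Take $g$ in that group with distinct eigenvalues $\alpha^{\pm1},\alpha'^{\pm1}\in1+p\bZ_p$. For all but finitely many $\alpha$, there is a good anticyclotomic point $z$ with $r(z)=r$ and $1+x_{\fq_0}(z)=\alpha^{-1}$. Then $1$ is a simple eigenvalue of both $g$ and $g^c$ on $V_z$.

Let $s_1,s_2\in\Sel_z$ be linearly independent. The representation $V_z$ and its conjugate have different determinants, so they are not isomorphic. By Lemma \ref{lem:cheb}, the vectors $(s_1(h),s_2(h),s_1(h^c),s_2(h^c))$ for $h\in\cN$ therefore span $V_z^4$. They form a group, so they are Zariski dense. We can thus find $\fl$ with $g_\fl\in g\cN$ such that evaluation at $\fl$ and $\bar\fl$ is surjective on $\Sel_z$. Conjugation identifies $\Sel_z$ with $\Sel_z^*$, so $\fl,\bar\fl$ are independent at $z$. By Lemma \ref{lem:first}, adding them lowers the generic corank to at most $r-2$. Repeating this gives (3).
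\end{proof}

\begin{lemma}\label{lem:pf}
Suppose that $T$ is the twist by an anticyclotomic character of a symplectic representation of $G_F$ with multiplier $\ep$, and that the $T_\fp^+$ come from Lagrangian subspaces at the places of $F$ above $p$. Let $C_Q^\flat$ be obtained from $C_Q$ over $R[[x]]^-$ by imposing the zero local condition at one prime of each pair $\fq,\bar\fq$. Then $C_Q^\flat$ is represented by an alternating matrix.

Let $\Pf_Q$ be its Pfaffian, taken to be zero if the size is odd. After any specialization $R\to\cO$, the elements $\Pf_Q^2$ and $D_Q$ agree in $\cO[[x]]^-$ up to a unit.
\end{lemma}

\begin{proof}
At each index, the induction of $T\otimes\Psi_Q$ to $G_F$ is symplectic, and the local conditions are Lagrangian. So duality gives an isomorphism between a minimal model and its shifted dual, which is skew-symmetric up to homotopy \cite[Chapter 6]{Ne1}. Averaging it with its transpose gives an alternating matrix, as in \cite[\S6]{MR}. The limit is alternating too.

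The cone of $C_Q^\flat\to C_Q$ is a sum of local Koszul complexes. Each is the cone of an endomorphism of a torsion complex, so it has trivial divisor.
\end{proof}

\section{Divisibility in regular weight}\label{sec:eis}

Put $j=p-1$. In this section, $V$ is the symplectic representation of $G_F$, with multiplier $\ep$, attached to a regular algebraic cuspidal representation of $\GL_4(\bA_F)$ of symplectic type that is unramified outside $S_0$. We assume that $V$ has an $\cO$-lattice $T_0$ lifting $A[p]$, and that $V$ is ordinary with flags lifting flags on $A[p]$. Its Hodge--Tate weights at $v\mid p$ are
\[
a_v>b_v>1-b_v>1-a_v,\qquad\text{and we assume }b_v>j.
\]
By \cite{Mok}, $V$ comes from a cuspidal representation $\pi$ of the quasi-split group $\U(2,2)$ attached to $K/F$. We take $\pi$ unramified outside $S_0$ and in the holomorphic discrete series at infinity. It is tempered \cite{Ca}. We enlarge $\cO$ freely, and write $\cO^\nr=\cO\otimes\bZ_p^\nr$ and $\cW_\cO=\cO\otimes\cW$.

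For an algebraic character $\eta$ of $G_K$, let $L^Q(\eta)$ be the value, by analytic continuation, of
\[
\prod_{w\notin S\cup Q}\det(1-Nw^{-1}\Fr_w\mid V\otimes\eta)^{-1}.
\]
Let $\Gamma$ be the Galois group of the compositum of the $\bZ_p$-extensions of $K$. We apply \S\ref{sec:sel} to the universal twist $T$ of $T_0\otimes\chi$ over $R=\cO[[\Gamma]]$.

Until \S\ref{ss:rev}, $Q=\bar Q$ is a finite set of admissible primes, and $\psi$ is a character of $\Delta_Q$. The word \emph{fixed} means independent of $Q$ and $\psi$. Recall that $\psi$ is locally trivial at $S$.

\subsection{Siegel Eisenstein series}

By the \emph{coefficients} of a holomorphic form on $\U(n,n)$ we mean its $q$-expansion coefficients on the Igusa tower, at the cusps given by $a\in\GL_n(\bA_{K,f})$ with $a_p\in\GL_n(\cO_K\otimes\bZ_p)$. They are indexed by semidefinite Hermitian matrices $h$. A form is \emph{integral} if its coefficients are $p$-integral. We use two results of Hida \cite{Hi1,Hi2}; see also \cite{EHLS}.
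\begin{itemize}
\item[(H1)] Integrality is preserved by translation by adelic elements prime to $p$.
\item[(H2)] At any tame level, let $\bT$ be the algebra generated by the spherical operators and the operators at $p$, acting on ordinary cuspidal $p$-adic forms. It is reduced and finite over the weight algebra, and classical cuspidal points of very regular weight are Zariski dense. If the degenerate coefficients of all prime-to-$p$ translates of an integral ordinary form lie in an open ideal of its coefficient ring, then its reduction is a cuspidal $p$-adic form, and the Hecke action on it factors through $\bT$.
\end{itemize}

Let $\varphi$ be a fixed character of $\Gamma$ of finite order, and put $\vartheta=\chi\varphi\psi$. Write $\vartheta_F$ for its restriction to $\bA_F^\times$, and $\epsilon_K$ for the character of $K/F$.

\begin{lemma}\label{lem:siegel}
Let $k>2n$ be even. Consider the holomorphic Siegel Eisenstein series of weight $k$ and character $\vartheta$ on $\U(n,n)$. Take fixed sections at the finite places of $S$, sections with values in $\cO[\Delta_Q]$ at $Q$, and spherical sections elsewhere. Multiply the series by
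\[
\prod_{i=0}^{n-1}L^{S\cup Q}(k-i,\vartheta_F\epsilon_K^i).
\]
Up to a fixed non-zero constant, the result has coefficients in $\cO^\nr[\Delta_Q]$.
\end{lemma}

\begin{proof}
The degenerate principal series at a finite place is irreducible, as $k>2n$. By (H1), we may therefore assume that the section at one place of $S_0$ is supported on the big cell, with Fourier transform supported on non-degenerate matrices. Then only non-degenerate $h$ occur.

By \cite[\S18]{Sh}, the coefficient at $h$ is, up to a fixed constant and a unit, the product of $N(\det h)^{k-n}$ and normalized local Whittaker integrals. Outside $S\cup Q$, these are polynomials over $\bZ$ in $\vartheta_F(v)Nv^{-k}$. At $Q$ and $S_0$ they are stable integrals, hence finite sums of values of the section times roots of unity of order prime to $p$ and powers of $Nv$.

At $v\mid p$, write the section as a Godement section. The Whittaker integral is then an integral of $\Phi(Z,Z^{-1}h)|\det Z|^{k-n}$ against a fixed finite order character of $\det Z$, where $\Phi$ is a fixed Schwartz function. On the support, $\det h/\det Z$ is bounded. So the product with $(\det h)^{k-n}$ has bounded denominators.
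\end{proof}

Taking $n=1$ and looking at the constant term, we see that a fixed non-zero multiple of $L^{S\cup Q}(2j,\vartheta_F)$ is the value at $\psi$ of an element $Z_Q\in\cO^\nr[\Delta_Q]$.

\begin{theorem}[{\cite{EHLS,EL}}]\label{thm:measure}
There are measures $\theta_Q$ on $\Gamma$, with values in the completion of $\cO^\nr[\Delta_Q]$, such that
\[
\theta_Q(\eta\psi)=C(\eta)L^Q(\chi\eta\psi)
\]
with $C(\eta)$ fixed, in each of the following cases:
\begin{itemize}
\item[(1)] $\eta=\ep^{-j}\varphi$, with $\varphi$ of finite order;
\item[(2)] $\eta$ is anticyclotomic, with Hodge--Tate weights $\pm(b_v-1)$ above each $v\mid p$.
\end{itemize}
In case {\rm(2)} we have $C(\eta)\ne0$.
\end{theorem}

\begin{proof}
This is the doubling construction of \cite{EHLS} for the single representation $\pi$. We explain the choice at $Q$ and the uniformity in $Q$.

The Eisenstein measure on $\U(4,4)$ is defined by its coefficients, which are products of local Whittaker integrals. The open orbit of $\U(2,2)\times\U(2,2)$ on the Siegel flag variety is a copy of $\U(2,2)$. At a prime below $Q$, we take the section given by the characteristic function of the first principal congruence subgroup in this orbit. As in Lemma \ref{lem:siegel}, its Whittaker integrals are integral measures on $\Gamma\times\Delta_Q$.

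Restrict the Eisenstein measure to $\U(2,2)\times\U(2,2)$, with the usual twist by the determinant on the second factor. Take the trace to the maximal compact subgroup at $Q$ in that factor, and apply the ordinary projector. These operations preserve integrality. At a dense set of characters, the result is a classical ordinary form of the weight of $\pi$ and of fixed tame level. So the measure takes values in a fixed lattice in a finite-dimensional space, and we pair it with fixed test vectors. The hypotheses on Hecke algebras in \cite{EHLS} are needed only when $\pi$ varies.

The zeta integrals at $Q$ equal $1$, and those at $S$ are fixed. The latter are computed in \cite[\S4]{EHLS} and \cite{EL}. They are volumes at $S_0$, non-zero gamma factors at infinity, and the modified Euler factors at $p$. These Euler factors are non-zero in case (2), because $\pi$ is tempered.
\end{proof}

The characters in (1) are dense. So $\theta_Q$ satisfies the relation \eqref{eq:norm} when a pair $\fq,\bar\fq$ is added.

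\subsection{Klingen Eisenstein series}

Fix $\varphi$ with $C(\ep^{-j}\varphi)\neq0$. In this subsection and the next, $\theta_Q$ and $D_Q$ denote the specializations at $\ep^{-j}\varphi$, and
\[
\eta=\ep^{-j}\chi\varphi\Psi_Q.
\]

\begin{proposition}\label{prop:klingen}
There are a fixed finite set $S'\supset S$, a fixed semisimple four-dimensional representation $W$ of $G_K$, and holomorphic forms $\cE_Q$ on $\U(3,3)$ with coefficients in $\cO^\nr[\Delta_Q]$, for $Q$ disjoint from $S'$, with the following properties.
\begin{itemize}
\item[(1)] $\cE_Q$ is an ordinary eigenform, unramified outside $S\cup Q$, with Galois representation $V\oplus\eta^{-1}\oplus\ep\eta^c$. The degenerate coefficients of its prime-to-$p$ translates are divisible by $\theta_Q$.
\item[(2)] Some $\cO$-linear combination $J_Q$ of coefficients of such translates satisfies
\[
J_Q(\psi)=e(\psi)\prod_{w\notin S'\cup Q}\det(1-\Fr_w\mid W\otimes\psi)^{-1}.
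\]
The product converges absolutely, $e(\psi)$ depends only on the local components of $\psi$ at $S'$, and $e(1)\ne0$.
\item[(3)] $W$ is Hodge--Tate. Either it is pure of even weight, or it contains $W_1\oplus W_1(1)$ for some $W_1\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $P\subset\U(3,3)$ be the stabilizer of an isotropic line, $N$ its unipotent radical, and $PwN$ the big cell. Consider the representation induced from $\pi$ and $\vartheta|\cdot|^{j-1/2}$. We normalize Galois representations so that it corresponds to $V\oplus\eta^{-1}\oplus\ep\eta^c$. Choose a section $f=\otimes f_v$ as follows.
\begin{itemize}
\item At infinity, take the lowest weight vectors of the holomorphic discrete series.
\item At $p$, take the ordinary vector. It exists because $\pi$ is ordinary and the six Hodge--Tate weights are distinct.
\item At $S_0$, take fixed non-zero vectors supported on $PwN$.
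\item At $v$ below $Q$, let $f_v$ be supported on $PwN(\cO_v)$, and equal to the spherical vector of $\pi_v$ on $wN(\cO_v)$.
\item Elsewhere, take the spherical vector.
\end{itemize}
The Eisenstein series $E(f)$ converges and is holomorphic. Its constant term along $P$ is $f$. We take $\cE_Q$ to be a fixed multiple of $\theta_QZ_QE(f)$.

\emph{Integrality.} We use the pullback formula (\cite[\S22]{Sh}, \cite[\S11.2]{SU}, \cite[\S3]{Wan}). Take a Siegel Eisenstein series of weight $2j+4$ on $\U(5,5)$, normalized as in Lemma \ref{lem:siegel}. Restrict it to $\U(3,3)\times\U(2,2)$, and integrate against a form in $\pi$ twisted by $\vartheta^{-1}\circ\det$. The result is
\[
L^Q(\ep^{-j}\vartheta)\,L^{S\cup Q}(2j,\vartheta_F)\,E(f'),
\]
where $f'$ is spherical outside $S\cup Q$, and $f'_v$ is a local integral over $\U(2,2)$ for $v\in S\cup Q$.

At a finite place, Siegel sections supported on the open orbit give every $f'_v$. At $v$ below $Q$, use the open embedding of $wN\times\U(2,2)$ in the Siegel flag variety. Take the characteristic function of $wN(\cO_v)\times K(v)$, where $K(v)$ is the first principal congruence subgroup. This gives $f'_v=\mathrm{vol}(K(v))f_v$. Dividing by the volume amounts to taking a trace to the maximal compact subgroup in the second variable.

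At infinity, the restriction of the holomorphic module of weight $2j+4$ contains the tensor product of our two discrete series, because $b_v>j$. A fixed holomorphic differential operator selects this summand. The local integral is non-zero by Schur orthogonality, since a non-zero real analytic section does not vanish on the open orbit. The differential operator multiplies coefficients by fixed polynomials in $h$.

Now take the coefficient, in the first variable and in the basis $\Delta_Q$, of the traced pullback. By Lemma \ref{lem:siegel} and (H1), it is an integral form on $\U(2,2)$ of fixed weight and level, up to a fixed constant. Such forms lie in a fixed lattice, so their integrals against a fixed form have bounded denominators. Hence $\cE_Q$ is integral for a suitable fixed multiple.

The degenerate coefficients of translates of $E(f)$ are coefficients of values of $f$. Up to units of $\cO[\Delta_Q]$, these values are prime-to-$p$ translates of finitely many fixed forms in $\pi$. So (H1) gives (1).

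\emph{The Fourier--Jacobi period.} For $Q=\emptyset$, some Fourier--Jacobi coefficient of $E(f)$ along $P$, of non-zero index, is non-zero. It is a Jacobi cusp form. Indeed, its degenerate coefficients come from $f(\gamma h)$, with $\gamma$ in the Siegel Levi subgroup $\GL_3(K)$ and $h\in P(\bA)$, and $\gamma h$ is not in the big cell at $S_0$. Hence it has a non-zero pairing with the product of a theta function and a form in a cuspidal representation $\pi'$ of $\U(2,2)$, with $\pi'_\infty$ in the holomorphic discrete series. Let $\mu_0$ be the splitting character of the Weil representation, so that $\mu_0|_{\bA_F^\times}=\epsilon_K$. Choose $S'$ so that these data are unramified outside it.

For general $Q$, the same Fourier--Jacobi coefficient of $\cE_Q$ has fixed level, because $f_v$ is invariant under $N(\cO_v)\rtimes\U(2,2)(\cO_v)$ for $v$ below $Q$. So a fixed multiple $J_Q$ of its pairing is an $\cO$-linear combination of coefficients.

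Only the big cell contributes when we unfold the pairing. We obtain an integral over $n\in N(\bA)$ of the trilinear period on $\U(2,2)$ of $f(wn)$, the translated theta function and the form in $\pi'$. At $v$ below $Q$, this integral contributes $1$. Outside $S'\cup Q$, the unramified computation for Fourier--Jacobi models (\cite{Bo}; compare \cite{GJRS}) says that it contributes
\[
\frac{L_v(j,\pi'^\vee\times\mu_0^{-1}\vartheta)}{L_v(j+\frac12,\pi\times\vartheta)\,L_v(2j,\vartheta_F)}.
\]
The denominators cancel against $\theta_QZ_Q$. This gives (2), with $W$ attached to $\pi'^\vee\times\mu_0^{-1}\chi\varphi|\cdot|^j$.

Both $\pi'$ and $\mu_0$ have half-integral infinity types, so $W$ exists and is Hodge--Tate. By \cite{Mok,Ca}, either $\pi'$ is tempered or its parameter contains a non-trivial Speh block. These are the two cases of (3).
\end{proof}

\subsection{Ribet's method}

Put $\xi=\ep\eta\eta^c$. Let $X_Q$ be the Pontryagin dual of the group of classes in $H^1(G_{K,S\cup Q},\cO[\Delta_Q]^\vee(\xi))$ that are locally trivial at $p$. The reduction of $\xi$ is non-trivial at each $\fp\mid p$, so $X_Q$ commutes with passage to quotients of $\cO[\Delta_Q]$. Allowing ramification at $\fq$ enlarges $X_Q$ by a cyclic module killed by $1-N\fq^{-1}\xi(\Fr_\fq)$. Therefore, for $Q\subset Q'$,
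\begin{equation}\label{eq:X}
\text{the image of }\Fitt(X_{Q'})\text{ contains }\Fitt(X_Q)\prod_{\fq\in Q'\setminus Q}(1-N\fq^{-1}\xi(\Fr_\fq)).
\end{equation}
At any character $\psi$, the Tate dual of $\xi$ is $\ep^{2j}$ times a character of finite order. So the specialization of $X_Q$ at $\psi$ is finite, by duality and Soul\'e's vanishing theorem for $H^2$ \cite{So}.

\begin{proposition}\label{prop:ribet}
There is an integer $\kappa$, bounded in terms of $\#Q$, such that $\theta_Q$ divides $J_Q(D_Qd)^\kappa$ for every $d\in\Fitt(X_Q)$.
\end{proposition}

\begin{proof}
Reduce $\cE_Q$ modulo $(\theta_Q,p^n)$, and let $B$ be the quotient of $\cO[\Delta_Q]$ by the annihilator of the reduction. It suffices to show that $(D_Qd)^\kappa=0$ in $B$ for every $n$. We may assume $B\ne0$. By (H2), we get a homomorphism $\bT\to B$, and we replace $\bT$ by the local factor through which it passes.

At the dense classical points of $\bT$, the Galois representations $\rho$ are pure of weight $-1$, satisfy $\rho^c\cong\rho^*(1)$, and are ordinary. At every $\fp\mid p$, the residual characters on the ordinary flag are those of
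\begin{equation}\label{eq:flag}
V_\fp^+,\quad\eta^{-1},\quad\ep\eta^c,\quad V/V_\fp^+,
\end{equation}
in this order. These six characters are distinct by Lemma \ref{lem:p}(3).

The image $\mathcal S$ of $\bT[G_K]$ in the product of the $\End(\rho)$ is a generalized matrix algebra \cite[Theorem 1.4.4]{BC}. Label its blocks $0,1,2$, corresponding to $V$, $\eta^{-1}$, $\ep\eta^c$, and let $A_{ik}$ be its entries. These are finite $\bT$-modules. The trace splits over $B$, so $A_{ik}A_{ki}$ maps to zero in $B$ for $i\neq k$. For $\{i,k,l\}=\{0,1,2\}$, \cite[Theorem 1.5.5]{BC} embeds
\begin{equation}\label{eq:ext}
\mathrm{Hom}_\bT(A_{ik}/A_{il}A_{lk},B^\vee)
\end{equation}
in the group of extensions of the $k$-th block by the $i$-th block tensored with $B^\vee$. The extensions obtained are $\mathcal S$-modules. The same result over the residue field, with Nakayama's lemma, bounds the number of generators of $A_{01}\oplus A_{21}$ in terms of dimensions of residual cohomology groups of $G_{K,S\cup Q}$. So this number $\kappa$ is bounded in terms of $\#Q$.

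Fix $\fp\mid p$. The image of $\bT[G_{K_\fp}]$ in $\mathcal S$ contains orthogonal idempotents $e_1,\dots,e_6$ lifting the characters \eqref{eq:flag}. It is upper triangular with respect to them, since this holds at each $\rho$. So $(e_1+e_2+e_3)Y$ is stable under $G_{K_\fp}$ for every $\mathcal S$-module $Y$. It follows that the extensions \eqref{eq:ext} for $(i,k)=(0,1)$ split at $\fp$ modulo $V_\fp^+$, and that those for $(i,k)=(2,1)$ split at $\fp$. The former lie in $H^1(C_Q\otimes B^\vee)$ and are killed by $D_Q$. The latter are killed by $d$. After tensoring with $B$, we get
\[
D_QA_{01}\subset A_{02}A_{21},\qquad dA_{21}\subset A_{20}A_{01}.
\]
Hence $D_Qd$ kills $(A_{01}\oplus A_{21})\otimes B$, and $(D_Qd)^\kappa$ lies in its Fitting ideal.

It remains to show that $A_{01}\oplus A_{21}$ is a faithful $\bT$-module, for then that Fitting ideal is zero. If it were not faithful, some $\rho$ would contain a character lifting the block $1$. Let $h_1>\dots>h_6$ be the Hodge--Tate weights of $\rho$ at $\fp$. By \eqref{eq:flag}, the character has weight $h_3$ at $\fp$ and weight $1-h_4$ at $\bar\fp$. Purity requires these to add up to $1$, which is impossible.
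\end{proof}

\subsection{Reversing the divisibility}\label{ss:rev}

\begin{lemma}\label{lem:X}
The Lie algebra of the image of $G_{K_\infty}$ in $\GL(V)\times\GL(W)$ contains an element $Y$ with a simple non-zero eigenvalue on $V$ that is not an eigenvalue on $W$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the reductive Lie algebra of the image of $G_K$. The Lie algebra in question is $\mathfrak g_0=\ker d\ep$, because $G_K$ acts on the Kummer part of $K_\infty$ through $\ep$, and on the centre of $\mathfrak g$ through a finite group. The condition on $Y$ is Zariski open, so we may extend scalars.

Since $V$ is irreducible, averaging a central element with $d\ep\ne0$ shows that the image of $\mathfrak g$ in $\End(V)$ contains the scalars. It also contains the Sen operator. So a Cartan subalgebra of $\mathfrak g_0$ has four distinct non-zero weights on $V$. We must show that they are not the four weights on $W$.

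Suppose that they are. Then $W$ contains no $W_1\oplus W_1(1)$, so it is pure of even weight. On a Cartan subalgebra of $\mathfrak g$, each weight of $W$ is a weight of $V$ plus $n\,d\ep$, and the Sen operator shows that $n\in\bZ$. Evaluating at logarithms of powers of Frobenius elements, we find that $W$ has weight $-1-2n$. This is odd, a contradiction.
\end{proof}

From now on, $Q$ is the set of auxiliary primes given by Proposition \ref{prop:Q}, and $\theta_Q$ is the limit of the measures of Theorem \ref{thm:measure}.

\begin{theorem}\label{thm:div}
$D_Q$ divides $\theta_Q$ in $\cW_\cO[[\Gamma]][[x]]$.
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} By Proposition \ref{prop:Q}(2), $D_Q$ is non-zero modulo the maximal ideal of the coefficient ring. By Weierstrass division, the quotient by $D_Q$ is a product of copies of the coefficient ring, compatibly with base change. So it suffices to prove the divisibility at each $\ep^{-j}\varphi$. If $C(\ep^{-j}\varphi)=0$ there is nothing to prove. Otherwise we fix $\varphi$, and with it $S'$ and $W$.

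Let $m$ be so large that $\nu_m$ is locally trivial at $S'$. Add $\fr_m$ and $\bar\fr_m$ to $Q$ at every index, and keep the quotient $\bZ/p^m$ of $\Delta_{\fr_m}$ as a finite variable. The Euler factors at these two primes are units, so at the trivial character of $\bZ/p^m$ we recover $\theta_Q$ and $D_Q$ up to units.

We will prove the divisibility at each character $\nu=\zeta^{\nu_m}$ for which $\zeta$ has order greater than $p^{m_0}$, with $m_0$ independent of $m$. An element of the group ring that vanishes at all these characters has augmentation divisible by $p^{m-m_0}$. So we will have $\theta_Q\in(D_Q,p^{m-m_0})$ for all large $m$, which suffices.

For a set $Q'=\bar Q'$ of auxiliary primes, write $\theta(Q')$, $D(Q')$, $J(Q')$ for the limits of the elements attached to $Q'\cup\{\fr_m,\bar\fr_m\}$, specialized at $\nu$. We shall use a chain $\emptyset\subset Q\subset Q_1\subset Q_2$. By \eqref{eq:X} and Soul\'e's theorem, we can choose limits $d(Q')$ of elements of the Fitting ideals along this chain, with $d(\emptyset)\ne0$ and with the norm relations of \eqref{eq:X}. Also $J(\emptyset)\neq0$ by Proposition \ref{prop:klingen}(2). Proposition \ref{prop:ribet} gives
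\begin{equation}\label{eq:rib}
\theta(Q')\ \text{ divides }\ J(Q')\,(D(Q')d(Q'))^\kappa.
\end{equation}
When the variables at newly added primes $\fq$ are set to zero, $\theta$ and $D$ acquire the factors $P_\fq$, and $Jd$ acquires the factors $P'_\fq$, where
\[
P_\fq=\det(1-g_\fq\mid V\otimes\eta),\qquad P'_\fq=\det(1-g_\fq\mid W\otimes\nu\Psi)\,(1-\eta\eta^c(g_\fq)).
\]
Here $\eta$ now includes $\nu$. For $\fq\in Q$ we have $\nu(g_\fq)=\nu(g_\fq^c)=\zeta$. So the values of $P_\fq$ and $P'_\fq$ at $x=0$ are non-zero polynomials in $\zeta$, independent of $m$. We choose $m_0\geq0$ so that our $\zeta$ is not a root of any of them.

\emph{Step 2: a new variable.} Let $Q_1=Q\cup\{\fq_*,\bar\fq_*\}$, where $g_{\fq_*}$ is a product of inertia elements at $\fr_m$ and $\bar\fr_m$ with $\nu(g_{\fq_*})=\nu(g^c_{\fq_*})=\zeta$. Write $x_*,\bar x_*$ for the new variables. The new Euler factors are non-zero constants at $x_*=\bar x_*=0$. Hence $J(Q_1)d(Q_1)\ne0$. Also, the points that are not good form a closed set of codimension at least two.

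Let $\tau\colon\cW_\cO\to\cO$ be any continuous linear form. We claim that $\tau\theta(Q_1)/D(Q_1)$ is regular at each point $z_0$ with $x_*=\bar x_*=0$. Granting this, $\tau\theta(Q)/D(Q)$ is regular at every point. As $D(Q)$ is prime to $p$, this quotient lies in $\cO[[x]]$. Since $\tau$ is arbitrary, $D(Q)$ then divides $\theta(Q)$.

To prove the claim, let $h$ be a prime factor of $D(Q_1)$ vanishing at $z_0$. It is enough to find one zero $z$ of $h$ such that $D(Q_1)$ divides $\theta(Q_1)$ in the completed local ring at $z$.

Let $Y$ be as in Lemma \ref{lem:X}, and let $\alpha_n$ be the corresponding eigenvalue of $\exp(p^nY)$. The $\alpha_n$ are distinct and tend to $1$. Since $h$ does not vanish identically on $x_*=0$, it has zeros near $z_0$ on the hyperplane
\[
H_n\colon\ 1+x_*=\alpha_n^{-1}
\]
for all large $n$. We discard the finitely many $n$ for which $J(Q_1)d(Q_1)$ vanishes on $H_n$, or for which $H_n$ contains a component of the non-good locus. We then find a good zero $z\in H_n$ of $h$, with $n$ as large and $z$ as close to $z_0$ as we wish.

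\emph{Step 3: the local argument.} Choose $g$ fixing $K_\infty K_\chi$ and the field of $\varphi$, and acting on $V\oplus W$ as $\exp(p^nY)$. Arrange that
\[
\lambda_{\fq_*}(g)=1,\qquad\lambda_\fq(g)=0\ \text{ for the other }\fq\in Q_1,\qquad\nu(g)=1,\qquad\nu(g^c)=\zeta.
\]
Then $1$ is a simple eigenvalue of $g$ on $V_z$. Lemma \ref{lem:cheb} gives primes $\fl_1,\dots,\fl_r$, where $r=r(z)$, that are independent at $z$ and have these Frobenius data. Let $Q_2$ be obtained by adding them and their conjugates to $Q_1$.

As $\nu(g^c)=\zeta$ and everything else is close to $1$, the factors $P_{\bar\fl_i}$ and $P'_{\bar\fl_i}$ are non-zero at $z$. So is $P'_{\fl_i}$, because $\alpha_n$ is not an eigenvalue of $g$ on $W$. Hence $J(Q_2)d(Q_2)$ does not vanish identically on $H_n$, where the new variables are zero.

We work in the completed local ring at $z$ with coefficients in $\cW$, which is a power series ring over a field. Put
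\[
\fy_i=(x_{\fl_i},x_{\bar\fl_i},P_{\fl_i}).
\]
The linear part of $P_{\fl_i}$ involves $x_*$ with non-zero coefficient, so $\fy_i$ is generated by part of a regular system of parameters. It is contained in the ideal of $H_n$. Therefore
\[
J(Q_2)d(Q_2)\notin\fy_i,\qquad\text{whereas}\qquad\theta(Q_2),\ D(Q_2)\in\fy_i
\]
by the norm relations.

By Lemma \ref{lem:first}, the leading form of $D(Q_2)$ is $x_{\fl_1}\cdots x_{\fl_r}$ up to a constant. So $D(Q_2)$ is square-free, and its prime factors have leading forms $\prod_{i\in I}x_{\fl_i}$, where the sets $I$ partition $\{1,\dots,r\}$. The factor attached to $I$ can lie in $\fy_i$ only if $i\in I$.

Now take the factor attached to $I$, and let $i\in I$. We may assume that $\theta(Q_2)\neq0$. Some prime factor of $\theta(Q_2)$ lies in $\fy_i$. By \eqref{eq:rib} it divides $D(Q_2)$, so it is the factor attached to $I$. Thus every prime factor of $D(Q_2)$ divides $\theta(Q_2)$, and hence $D(Q_2)$ does. Finally we set the new variables to zero and cancel the non-zero factor $\prod P_{\fl_i}P_{\bar\fl_i}$. This shows that $D(Q_1)$ divides $\theta(Q_1)$ at $z$.
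\end{proof}

\section{Main results}\label{sec:main}

\subsection{Bessel periods}

Let $G=\mathrm{PGSp}_4$, with Siegel parabolic subgroup $MN$. The matrix $\beta$ and the standard additive character $\mathbf e$ define a character $\mathbf e_\beta$ of $N(\bA)$. Its connected stabilizer in $M$ is the torus $K^\times/F^\times$. For a unitary character $\mu$ of $\bA_K^\times/K^\times\bA_F^\times$, the Bessel period of a cusp form $f$ is
\[
\cB_\mu(f)=\int_{[K^\times/F^\times]}\int_{[N]}f(tn)\,\mu(t)\,\mathbf e_\beta(n)^{-1}\,dn\,dt.
\]
Let $I_{\mu_v}$ be the corresponding regularized local integral of matrix coefficients.

\begin{theorem}[{Furusawa--Morimoto \cite{FM}}]\label{thm:FM}
Let $\sigma$ be a tempered cuspidal representation of $G(\bA_F)$. For factorizable $f,f'\in\sigma$, and a finite set $\Sigma$ of places outside which all data are unramified,
\[
\cB_\mu(f)\overline{\cB_\mu(f')}=C_{\sigma,\Sigma}\,L^\Sigma(\tfrac12,\sigma\times\mu)\prod_{v\in\Sigma}I_{\mu_v}(f_v,f'_v).
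\]
The constant $C_{\sigma,\Sigma}$ is non-zero and does not depend on $\mu$.
\end{theorem}

We need two local lemmas. Let $v\notin S_0$ be a finite place split in $K$, with uniformizer $\varpi$ and norm $q$. Let $\sigma_v$ be tempered and unramified, with spherical vector $f^0$. After an integral change of basis, the torus is the image of a cocharacter $t$ of the diagonal torus. Let $\gamma$ and $\delta$ be the short and long simple roots, with root subgroups $u_\gamma$ and $u_\delta$. Then $\mathbf e_\beta$ is supported on the root $\gamma+\delta$, and $\langle\gamma,t\rangle=\langle-\delta,t\rangle=1$.

We use the Whittaker model for the simple roots $\gamma+\delta$ and $-\delta$. Novodvorsky's integral
\[
\cZ_\mu(f)=\int_{F_v^\times}\int_{F_v}W_f(t(s)u_\delta(x))\,\mu(s)|s|^{-1}\,dx\,d^\times s
\]
is the unique Bessel functional up to scalars. It satisfies $\cZ_\mu(f^0)=L(\frac12,\sigma_v\otimes\mu)$ for unramified $\mu$. Its functional equation, for the Weyl element of $M$, has factor $\epsilon(\frac12,\mu)^4$ for ramified $\mu$. See \cite[\S\S2.6, 7.1]{RS}.

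\begin{lemma}\label{lem:q}
\begin{itemize}
\item[(1)] We have $I_\mu=C_v\,\cZ_\mu\otimes\overline{\cZ_\mu}$, with $C_v$ independent of the unitary character $\mu$.
\item[(2)] Put
\[
H_v=q^{-1}\sum_{a\in\varpi^{-2}\cO_v/\cO_v}\ \sum_{b\in\varpi^{-1}\cO_v/\cO_v}\mathbf e(-b)\,u_\gamma(a)u_{-\delta}(b).
\]
Then $H_vf^0$ is fixed by $t(1+\varpi\cO_v)$, and $(q-1)\cZ_\mu(H_vf^0)=1$ for every $\mu$ that is at most tamely ramified.
\end{itemize}
\end{lemma}

\begin{proof}
(1) This is an instance of unfolding \cite[\S\S9.5, 18.4]{SV}. By uniqueness, it suffices to compare the two sides on one vector. Realize $\sigma_v$ as a unitary principal series, in functions on the upper unipotent group. Let $f$ have compact support, and put $f^\flat(a)=\int_Nf(u_\gamma(a)n)\mathbf e_\beta(n)^{-1}dn$. We may take for $f^\flat$ any function in $C_c^\infty(F_v^\times)$.

The torus acts on $f^\flat$ by unitary dilations. So $I_\mu(f,f)$ is a constant times the squared absolute value of a Mellin transform of $f^\flat$ on the unitary line. In $\cZ_\mu(f)$, insert the Jacquet integral and integrate over $x$. At $s=1$ this gives
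\[
\int\omega(b)|b|^{-1}\mathbf e(-b)\widehat{f^\flat}(\pm1/b)\,db
\]
for a unitary character $\omega$. Integrating over $s$ and applying Tate's local functional equation, we obtain the same Mellin transform times two central $\gamma$-factors of unitary characters. These have absolute value $1$.

(2) Let $f^1$ be the result of applying $q^{-1}\sum_b\mathbf e(-b)u_{-\delta}(b)$ to $f^0$. Then $s\mapsto W_{f^1}(t(s))$ is the characteristic function of $1+\varpi\cO_v$. The vector $f^1$ is fixed by $u_\gamma(\cO_v)$ and $u_\delta(\varpi^2\cO_v)$. The commutator of $u_\delta(x)$ and $u_\gamma(a)$ has coordinate $\pm ax$ at $\gamma+\delta$. So the sum over $a$ multiplies the integrand by $q^2$ times the characteristic function of $x\in\varpi^2\cO_v$. The integral is therefore the volume of $1+\varpi\cO_v$. The invariance is clear.
\end{proof}

\begin{lemma}\label{lem:ord}
Let $f$ be a non-zero Iwahori-fixed eigenvector for the $U$-operators in $\sigma_v$, and suppose that the Satake parameter is regular. Then $\cZ_1(bf)\ne0$ for some $b$ in the upper Borel subgroup of $M(F_v)$.
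\end{lemma}

\begin{proof}
In a suitable realization of $\sigma_v$ as a unitary principal series, $f$ is the Iwahori-fixed vector supported on the open Bruhat cell. Its translates by the Borel subgroup of $G$ span all vectors supported on that cell. Exactly three other cells have non-zero $(N,\mathbf e_\beta)$-coinvariants, namely those whose set of roots contains $\gamma+\delta$. Each contributes a line, on which $t(s)$ acts with absolute value $|s|^{\pm1/2}$. So the invariant functional $\cZ_1$ does not vanish on the open cell.
\end{proof}

From now on, we assume that $L(A/K,\chi,1)\ne0$. The local parameters of $A$ are tempered. By (c) and \cite{PT}, at each finite place some member of the $L$-packet of $G(F_v)$ has a $(\beta,\chi_v)$-Bessel functional. At infinity, the holomorphic limit of discrete series of weight two has one. The tensor product of these representations is cuspidal automorphic, by (b) and \cite{GT}. The local integrals $I_{\chi_v}$ are non-zero on them \cite{Wa,Luo}.

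Theorem \ref{thm:FM} now gives a holomorphic Hilbert--Siegel eigenform of weight two, of level supported on $S_0$, with non-zero period $\cB_\chi$. Let $\Phi$ be an ordinary $p$-stabilization. By Lemma \ref{lem:ord}, there is $g_p\in M(F\otimes\bQ_p)$ such that $g_p^{-1}(K\otimes\bQ_p)^\times g_p$ is upper triangular and
\begin{equation}\label{eq:nonzero}
\cB_\chi(g_p\Phi)\neq0.
\end{equation}

\subsection{Bessel periods in the Hida family}

We recall what we need from Hida theory for $G$; see \cite{Hi1} and \cite[\S\S4, 7]{BCGP1}. Let $\Lambda$ be the weight algebra, a power series ring in $2[F:\bQ]$ variables. Localizing the ordinary cuspidal $\Lambda$-adic forms at the maximal ideal of $\Phi$ gives a finite free $\Lambda$-module $\mathcal M$. Its Hecke algebra $R$ is local, reduced, and finite and torsion-free over $\Lambda$.

The form $\Phi$ lies in the fibre of $\mathcal M$ at weight $(2,2)$, after extension of scalars, and defines a point $y_0$ of $R$. Consider weights $(k_{1,v},k_{2,v})\equiv(2,2)\pmod{2(p-1)}$ with $k_{2,v}$ and $k_{1,v}-k_{2,v}$ large. There the fibre is spanned by classical eigenforms whose representations are unramified at $p$. We call the corresponding points of $R$ \emph{regular}.

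There is a symplectic ordinary representation $T_R$ of $G_F$ over $R$, with multiplier $\ep$, which specializes to $T_p(A)$ at $y_0$. Since $A[p]$ is irreducible, the automorphic representation at a regular point is of general type, hence tempered. Its Galois representation satisfies the assumptions of \S\ref{sec:eis}, with $b_v-1=(k_{1,v}-k_{2,v})/2$.

For $g\in M(F\otimes\bQ_p)\times G(\bA_f^p)$, the $\beta$-th $q$-expansion coefficient at $g$ is a $\Lambda$-linear map
\[
\mathcal M\longrightarrow\Lambda\widehat\otimes\bZ_p^\nr,\qquad f\longmapsto a_f(g).
\]
It is left invariant under $K^\times$. On the right, it transforms by the universal weight under the integral upper Borel subgroup of $M$ at $p$. For a classical form, it is the vector-valued Fourier coefficient at $g$, moved by the $p$-component of $g^{-1}$ in the weight representation and then projected to the extreme weight.

As $p\nmid h_K$ and $p$ splits completely in $K$, there is a unique anticyclotomic character $\Xi\colon\Gamma\to\Lambda^\times$ such that $t\mapsto\Xi(t)a_f(tg_p)$ is locally constant at $p$. It is trivial in weight $(2,2)$. At a regular point, its Hodge--Tate weights are $\pm(b_v-1)$.

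For a set $Q=\bar Q$ of admissible primes, let $\Psi_Q^-$ be the anticyclotomic quotient of $\Psi_Q$. Put $H_Q=\prod H_v$, the product being over the places $v$ below $Q$. We define
\[
B_Q(f)=\sum_t(\chi\Xi\Psi_Q^-)(t)\,a_f(tg_pH_Q).
\]
Here $t$ runs over $\bA_{K,f}^\times/K^\times\bA_{F,f}^\times U$. The open compact subgroup $U$ is $t(1+\varpi\cO_v)$ below $Q$, is small and fixed at $S$, and is maximal elsewhere. The coefficients of $H_Q$ are $p$-integral, so $B_Q$ is integral.

Since $g_p^{-1}tg_p$ is upper triangular, it acts on the extreme weight through a character. So, for a classical eigenform $f$ at a point $y$ and an anticyclotomic character $\psi$,
\begin{equation}\label{eq:B}
B_Q(f)(\psi)=\prod_v(Nv-1)\cdot\cB_{\chi\Xi_y\psi}(H_Q\tilde f).
\end{equation}
Here $v$ runs below $Q$, and $\tilde f$ is an automorphic form independent of $Q$ and $\psi$, spherical outside $S$.

We now take $Q$ as in Proposition \ref{prop:Q}, pass to the limit, and obtain
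\[
B_Q\colon\mathcal M\longrightarrow(\Lambda\widehat\otimes\cW)[[x]]^-.
\]
Let $\Pf_Q\in R[[x]]^-$ be the Pfaffian of Lemma \ref{lem:pf} for $T=T_R\otimes\chi\Xi$.

\begin{proposition}\label{prop:B}
\begin{itemize}
\item[(1)] $B_Q(\Phi)$ is non-zero at $x=0$.
\item[(2)] If $f$ is an eigenform at a regular point $y$, then $\Pf_Q(y)$ divides $B_Q(f)$ in $\cW_\cO[[x]]^-[1/p]$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Apply \eqref{eq:B}, the uniqueness of Bessel functionals and Lemma \ref{lem:q}(2). At each index, the value at $\psi=1$ is a fixed non-zero multiple of
\[
\cB_\chi(g_p\Phi)\prod_vL(\tfrac12,\sigma_v)^{-1},
\]
where $\sigma$ is the representation of $\Phi$. The local factors tend to $\det(1-g_\fq\mid T_p(A))$. So the claim follows from \eqref{eq:nonzero} and Proposition \ref{prop:Q}(1).

(2) By linearity, we may assume that $\tilde f$ lies in one irreducible representation. We work at one index, with $\psi$ ramified at every prime of $Q$, and put $\mu=\chi\Xi_y\psi$. Comparing Theorem \ref{thm:FM} for $\Sigma=S$ and $\Sigma=S\cup Q$ at unramified data shows that $C_{\sigma,S\cup Q}\prod C_v=C_{\sigma,S}$. By Lemma \ref{lem:q}, we then have, for any fixed $f'$ spherical outside $S$,
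\[
\prod_v(Nv-1)^2\,\cB_\mu(H_Q\tilde f)\,\overline{\cB_\mu(H_Qf')}=C(f')\,L^Q(\mu),
\]
with $C(f')$ independent of $Q$ and $\psi$.

Complex conjugation replaces $(\beta,\mu)$ by $(-\beta,\mu^{-1})$. We undo this by translating by a rational element of $M$, the product of $\mathrm{diag}(1,1,-1,-1)$ and a reflection preserving $\beta$. Below $Q$, the first factor carries the conjugate of $H_vf^0$ back to $H_vf^0$. By the local functional equation, the reflection multiplies the period by $\epsilon(\frac12,\mu_v)^{\pm4}$ and a value of $\mu_v$. Choose $f'$ so that this operation carries it to $\tilde f$ away from $Q$. Theorem \ref{thm:measure}(2) then gives
\[
B_Q(f)(\psi)^2=C'\,u(\psi)\,\theta_Q(\Xi_y\psi).
\]
Here $C'$ is a constant, possibly zero, independent of $Q$ and $\psi$. The element $u$ is a product of $p$-adic units, group elements and universal Gauss sums or their inverses. A universal Gauss sum has augmentation $-1$, so $u$ is a unit of the group ring.

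The identity therefore holds in the group ring after multiplication by $\prod x_\fq$. In the limit we can cancel this factor, so $B_Q(f)^2=C'u\,\theta_Q(\Xi_y)$. By Theorem \ref{thm:div} and Lemma \ref{lem:pf}, the right side is divisible by $\Pf_Q(y)^2$. The claim follows since the ring is normal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:final}
Assume {\rm(a)}, {\rm(b)}, {\rm(c)} and $L(A/K,\chi,1)\ne0$. Then $H^1_f(K,V_p(A)\otimes\chi)=0$ for all large $p$ as in Lemma \ref{lem:p}.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:B}(1), there is a continuous linear form $\tau\colon\cW\to\bZ_p$ such that $B:=\tau B_Q$ satisfies $B(\Phi)(0)\neq0$. We regard $B$ as a power series with coefficients in the $R$-module $\mathcal M^*=\mathrm{Hom}_\Lambda(\mathcal M,\Lambda)$. Proposition \ref{prop:B}(2) also holds for $B$.

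If the alternating matrix of Lemma \ref{lem:pf} had odd size, then $\Pf_Q=0$. Then $B$ would vanish at a dense set of weights, and so would be zero. Hence the size is even. The complexes $C_Q^\flat$ and $C_Q$ agree at good points. So Proposition \ref{prop:Q}(3) and parity show that $\Pf_Q(y_0)\ne0$. We restrict to a one-parameter subgroup $1+x_\fq=(1+X)^{n_\fq}$ of the anticyclotomic locus on which $\Pf_Q(y_0)$ is still non-zero. Let $m$ be its order of vanishing at $X=0$.

Choose a closed disc around $X=0$ containing no other zero of $\Pf_Q(y_0)$. Then choose a small affinoid neighbourhood $\mathcal U$ of $y_0$ in the rigid space of $R$, finite over a polydisc in weight space. By Weierstrass preparation, on the product of $\mathcal U$ and the disc, $\Pf_Q$ is a unit times a monic polynomial $P\in\cO(\mathcal U)[X]$ with $P(y_0)=X^m$. Weierstrass division in the finite $\cO(\mathcal U)$-module $\mathcal M^*_{\mathcal U}$ gives
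\[
B=PB'+B'',\qquad\deg B''<m.
\]
Let $f$ be an eigenform at a regular point $y\in\mathcal U$. Then $B''(f)$ is the remainder of $B(f)$ on division by $P(y)$, so it is zero. These eigenforms span the fibres of the projective module $\mathcal M_{\mathcal U}$ at a Zariski dense set of weights. Hence $B''=0$.

Evaluating at $\Phi$ gives $B(\Phi)=X^mB'(\Phi)$. Since $B(\Phi)(0)\ne0$, we get $m=0$. So $C_Q^\flat$ is acyclic at the point given by $y_0$ and $x=0$. This point is good by Proposition \ref{prop:Q}(1). The Selmer group of $V_p(A)\otimes\chi$ with the ordinary local conditions therefore vanishes. As $A$ has good ordinary reduction at $p$, this group is $H^1_f(K,V_p(A)\otimes\chi)$.

Finally, complex conjugation exchanges the $\chi$-part and the $\chi^{-1}$-part of the Selmer group of $A/K_\chi$. The remaining assertions of Theorem \ref{thm:main} follow from the Kummer sequence.
\end{proof}

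\end{document}
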